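# Critical level-set percolation for the Gaussian free field in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the excursion set above level $h$ of the Gaussian free field on $\mathbb Z^d$, at and near its critical level $h_*$. For all sufficiently large $d$, we prove that there is no infinite cluster at $h_*$. The percolation probability below $h_*$ is at most of order $h_*-h$, the critical cluster of the origin has at least $n$ sites with probability of order $n^{-1/2}$, and the mean cluster size diverges like $(h-h_*)^{-1}$. We also show that the critical density is asymptotic to $1/(2d)$. The main tool is a van den Berg–Kesten inequality for open sets of bounded mutual energy. Continuity of the transition in low dimension remains open.

## 0 Introduction

This article concerns the excursion sets of the Gaussian free field on $\mathbb Z^d$ at their percolation threshold. The model was studied in [BLM], and its two off-critical phases are now well understood. Much less is known at the critical level, because the field has long-range correlations and lacks the inequalities used for independent percolation. Here we treat the critical level when $d$ is large.

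Let $d\ge3$, let $g$ be the Green function of simple random walk on $\mathbb Z^d$, and let $\varphi$ be the centered Gaussian field with covariance $g$. Write $\mathcal C^h$ for the nearest-neighbor cluster of the origin in $\{x:\varphi_x\ge h\}$, and set
$$\eta(h)=\mathbb P[|\mathcal C^h|=\infty],\qquad \chi(h)=\mathbb E|\mathcal C^h|,\qquad h_*=\inf\{h:\eta(h)=0\}.\tag{0.1}$$

Rodriguez and Sznitman [RS] proved that $h_*$ is finite, that connection probabilities decay stretched exponentially above a finite level $h_{**}\ge h_*$, and that $h_*>0$ for large $d$. Positivity was extended to all $d\ge3$ in [DPR1]. The equality $h_*=h_{**}$ was proved in [DGRS], and sharper off-critical decay rates in [GRS]. The closest result in high dimension is that of Drewitz and Rodriguez [DR]:
$$h_*\sim\sqrt{2\log d},\qquad \mathbb P[\varphi_0\ge h_*]=d^{-1+o(1)},\qquad\text{as }d\to\infty.\tag{0.2}$$
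To our knowledge, it was not known in any dimension whether $\eta(h_*)=0$.

More is known for two related models. For the free field on the metric graph, the critical level is $0$, and exact identities give access to critical exponents, see [Lu], [DPR2], [CD]. These identities do not describe the clusters in (0.1). For Bernoulli percolation, mean-field behavior in high dimension is due to [AN], [BA], [HS]. Absence of critical Bernoulli percolation in all dimensions was proved in 2026, see [Le], [O], which follow the reduction in [KNi], and see [WY] for another proof.

We show in Theorem 3.2 that there is $d_0$ such that, for all $d\ge d_0$,
$$\eta(h_*)=0,\qquad\text{and more precisely}\qquad \eta(h)\le C(h_*-h)\quad\text{for }h\le h_*.\tag{0.3}$$
In the same dimensions, two critical exponents take their mean-field values:
$$\mathbb P[|\mathcal C^{h_*}|\ge n]\asymp n^{-1/2}\quad(n\ge1),\qquad \chi(h)\asymp(h-h_*)^{-1}\quad(h_*<h\le h_*+1).\tag{0.4}$$
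The constants here may depend on $d$. We also sharpen (0.2) to
$$\lim_{d\to\infty}2d\,\mathbb P[\varphi_0\ge h_*]=1,\qquad\text{that is,}\qquad h_*^2=2\log d-\log\log d-\log\pi+o(1).\tag{0.5}$$
One expects $\eta(h_*)=0$ for every $d\ge3$. We do not prove this, and our $d_0$ is very large.

Let us outline the proofs. Proposition 1.2 shows that open sets of bounded mutual energy may be treated as independent, at the cost of a constant factor. It is proved by Gaussian interpolation, with auxiliary random links that cancel the positive terms of the derivative.

To apply it, we must show that open paths rarely come back close to themselves. We first assume that balls in the graph distance of the cluster have at most linear mean volume. Paths without long near-returns then satisfy a convolution inequality, and lattice symmetry forces their endpoints to spread out (Lemmas 1.4 and 2.2). An induction on scales extends the resulting estimate to all paths (Proposition 2.3). This improves the assumed volume bound, and a continuity argument removes the assumption.

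Several ideas come from earlier work. Splitting off an independent Gaussian field in high dimension appears in [RS]. The continuity argument is customary in the lace expansion [HS], and is used without that expansion in [DP]. Tree diagrams and the differential inequalities for $\chi$ go back to [AN]. The comparison of balls of radii $n$ and $2n$ through pivotal edges is due to Kozma and Nachmias [KNa]. The entropy argument that leads from $\chi$ to the other upper bounds is Hutchcroft's [H], building on [DM].

Section 1 contains the notation and the decoupling inequality. Section 2 derives the consequences of the volume assumption. Section 3 removes the assumption and proves (0.3)–(0.5).

Constants $c,C$ are positive and independent of $d$, unless written $c(d),C(d)$. Other dependences are also indicated. The dimension is always taken large in terms of all numerical parameters.

## 1 Notation and basic tools

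This section sets up a two-layer version of the model and proves the estimates that need no assumption on cluster growth.

We write $g(x)=g(0,x)$. For $x\ne0$, unit vectors $e$, $y,z\in\mathbb Z^d$ and $t>0$,
$$1\le g(0)\le1+\tfrac Cd,\quad g(x)\le\tfrac Cd,\quad g(e)\ge\tfrac1{2d},\quad g(y+z)\ge\tfrac12g(y)g(z),\quad|\{g\ge t\}|\le Ct^{-2}.\tag{1.1}$$
The first bound is in [RS, Lemma 1.1]. The next three follow from it and the Markov property, since $g(x)\le g(e)=g(0)-1$. For the last, $\sum_xg(x)^2$ is the mean of $\hat g^2$, where $1/\hat g(k)=d^{-1}\sum_i(1-\cos k_i)$. This expression is an average of its five-dimensional analogues. By Jensen's inequality, $\sum_xg(x)^2$ is thus at most its finite value for $d=5$.

Besides (0.2), we use one result on the model. By [RS, Theorem 2.6] and [DGRS], the diameter of $\mathcal C^h$ has a stretched exponential tail when $h>h_*$. Hence
$$|\mathcal C^h|\text{ has moments of all orders, for }h>h_*.\tag{1.2}$$

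Fix $\beta\in[0,1]$ and $h>0$ with $1.9\log d\le h^2\le2.1\log d$. By (0.2), this covers $[h_*-1,h_*+1]$. As $\hat g\ge\frac12$, there is a centered Gaussian field $\xi$ with covariance $g(x,y)-\frac121_{x=y}$.

Let $V=\mathbb Z^d\times\{1,2\}$ consist of two copies of the lattice, called *layers*, with no edges between them. We call elements of $V$ *vertices* and elements of $\mathbb Z^d$ *sites*. Functions of sites are applied to vertices by projection. Let $Z_v$, $v\in V$, be independent $\mathcal N(0,\frac12)$ variables, independent of $\xi$. A vertex $v$ is *open* if $\xi_v+Z_v\ge h$ and an independent trial of probability $\beta$ succeeds. We write $p$ for the probability of this event.

For $\beta=1$, each layer is a copy of $\{\varphi\ge h\}$. Given $\xi$, vertices are open independently, with probabilities $\beta\mathsf p(\xi_v)$, where $\mathsf p(s)=\mathbb P[s+Z_v\ge h]$. Gaussian vectors with nonnegative covariances are positively associated [P]. So increasing functions of $\xi$ and of the set of open vertices are positively correlated.

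All paths are self-avoiding nearest-neighbor paths. The *size* of a path is its number of vertices. Let $B(v,n)$ be the set of endpoints of open paths of size at most $n$ that start at $v$. With $o=(0,1)$, we set
$$B_n=|B(o,n)|,\qquad m(n)=2d\,\mathbb E[B_n].$$
In particular, $m(1)=2dp$. If $E(v)$ denotes the translate of an event $E=E(o)$, translation invariance gives
$$\mathbb P[E(v)\text{ occurs for some }v\in B(o,n)]\le\mathbb E[B_n;E]\le\|B_n\|_2\,\mathbb P[E]^{1/2}.\tag{1.3}$$

**Lemma 1.1.** *Suppose that $\Gamma\subset V$ has at most $d^{1/4}$ vertices and lies over $n$ sites, $j$ of which are used in both layers. Then $\mathbb P[\Gamma\text{ is open}]\le2p^nd^{-j/4}$.*

*Proof.* Let $\Sigma$ be the covariance matrix of $(\xi_v+Z_v)_{v\in\Gamma}$. Let $\Sigma_0\ge\frac12I$ be obtained by erasing the entries between different sites. By (1.1), $(1-\delta)\Sigma_0\le\Sigma\le(1+\delta)\Sigma_0$ with $\delta=Cd^{-3/4}$. So the density of $\mathcal N(0,\Sigma)$ is at most $e^{C\delta|\Gamma|}$ times that of $\mathcal N(0,(1+\delta)\Sigma_0)$, under which different sites are independent.

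Under the latter law, one coordinate exceeds $h$ with probability at most $e^{C\delta h^2}\mathbb P[\varphi_0\ge h]$. The average of two coordinates over the same site has variance $\frac34+o(1)$. Both therefore exceed $h$ with probability at most $e^{-(2/3-o(1))h^2}\le d^{-1/4}\mathbb P[\varphi_0\ge h]$. The trials contribute at most $\beta^n$, and $\delta h^2|\Gamma|=o(1)$. ∎

For a family $\mathcal A$ of finite subsets of $V$, let $\mathbb P[\mathcal A]$ be the probability that some member is open. The next inequality is our substitute for that of [BK].

**Proposition 1.2 (Decoupling).** *Let $\mathcal A_1,\dots,\mathcal A_K$ be such families. Let $\lambda_i\ge\sqrt{\log d}$ be a function on the sites used by $\mathcal A_i$, with $\sum_xe^{-\lambda_i(x)^2/2}\le\frac12$. Call $(\Gamma_1,\dots,\Gamma_K)\in\prod_i\mathcal A_i$ admissible if*
$$\sum_{i<j}\ \sum_{u\in\Gamma_i,\,v\in\Gamma_j}\lambda_i(u)\lambda_j(v)g(u,v)\le1.\tag{1.4}$$
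*Then*
$$\mathbb P[\text{some admissible tuple is open}]\le e^{36}\,2^K\prod_i\mathbb P[\mathcal A_i].\tag{1.5}$$

*Proof.* By monotone convergence, we may assume that the families are finite. Set $q_{i,v}(s)=\beta\mathsf p(s\vee(-\lambda_i(v)))$. The Gaussian bound $\mathsf p'(s)/\mathsf p(s)\le\sqrt2+2(h-s)_+$ gives
$$0\le q_{i,v}'\le6\lambda_i(v)\,q_{i,v}.\tag{1.6}$$

Take independent copies $\xi^1,\dots,\xi^K$ of $\xi$, and put $\xi^{i,t}=\sqrt t\,\xi+\sqrt{1-t}\,\xi^i$ for $t\in[0,1]$. Given these fields, let $\omega^1,\dots,\omega^K$ be independent product configurations, where $v$ is open in $\omega^i$ with probability $q_{i,v}(\xi_v^{i,t})$. Independently, for $i<j$ and $u,v\in V$, place a *link* $(i,u;j,v)$ with probability
$$1-\exp\{-36\,t\,\lambda_i(u)\lambda_j(v)g(u,v)\}.$$
An admissible tuple is *successful* if each $\Gamma_i$ is open in $\omega^i$, and no link $(i,u;j,v)$ has $u\in\Gamma_i$ and $v\in\Gamma_j$. Let $\Phi$ be the indicator that a successful tuple exists. Let $H$ be its conditional mean given the fields, and $G(t)=\mathbb E[\Phi]$.

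We claim that $G$ is nonincreasing. Mollifying the $q_{i,v}$ preserves (1.6), so for this claim we may suppose them smooth. Gaussian interpolation gives
$$G'(t)=\mathbb E[\partial_tH]+\sum_{i<j}\sum_{x,y}\big(g(x,y)-\tfrac121_{x=y}\big)\,\mathbb E[\partial_{i,x}\partial_{j,y}H].\tag{1.7}$$
Here $\partial_t$ acts on the link probabilities, and $\partial_{i,x}$ is the derivative in $\xi_x^{i,t}$.

Let $N_{i,u;j,v}$ be the event that successful tuples exist and that all of them satisfy $u\in\Gamma_i$ and $v\in\Gamma_j$. This is exactly the event that the link $(i,u;j,v)$ is absent and pivotal. Hence
$$\mathbb E[\partial_tH]=-36\sum_{i<j}\sum_{u,v}\lambda_i(u)\lambda_j(v)g(u,v)\,\mathbb P[N_{i,u;j,v}].$$
As $\Phi$ is increasing in $\omega^i_u$ and $\omega^j_v$, its mixed difference in these two variables satisfies
$$\Phi_{11}-\Phi_{10}-\Phi_{01}+\Phi_{00}\le1\{\Phi_{11}=1,\ \Phi_{10}=\Phi_{01}=0\}.$$
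The event on the right, together with $\omega^i_u=\omega^j_v=1$, is again $N_{i,u;j,v}$. By (1.6),
$$\mathbb E[\partial_{i,x}\partial_{j,y}H]\le36\,\lambda_i(x)\lambda_j(y)\sum_{u\text{ over }x,\ v\text{ over }y}\mathbb P[N_{i,u;j,v}].$$
Thus $G'\le0$ in (1.7), and $G(1)\le G(0)$.

To bound $G(1)$ from below, condition on $\xi$. As in [BK], replace the state of each vertex in turn by $K$ independent copies, the $i$-th being used by $\Gamma_i$. This cannot decrease the probability that an admissible tuple is open. Indeed, the sets of an admissible tuple are disjoint by (1.4), so a tuple that needs the vertex needs only one of its copies. Raising $\beta\mathsf p$ to $q_{i,v}$ increases the probability further. Finally, a given admissible tuple carries no link with probability at least $e^{-36}$. So the left side of (1.5) is at most $e^{36}G(1)$.

At $t=0$, the $\omega^i$ are independent. The increasing event that $\xi^i_x\ge-\lambda_i(x)$ for all $x$ has probability at least $\frac12$, and on it the truncation has no effect. By positive association, $\omega^i$ contains an open member of $\mathcal A_i$ with probability at most $2\mathbb P[\mathcal A_i]$. Hence $G(0)\le2^K\prod_i\mathbb P[\mathcal A_i]$. ∎

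We mostly use the following special case. Let $S\ge d^{1/1000}$. Two vertices are *$S$-related* if $g(u,v)\ge S^{-7}$. Two sets are *$S$-separated* if no vertex of one is $S$-related to a vertex of the other. Let $J_S$ be the set of sites within distance one of $\{g\ge S^{-7}\}$. By (1.1), each vertex is related to at most $CS^{14}$ vertices. If $S\ge d$, neighbors are related and $|J_S|\le S^{16}$.

Suppose that each member of $\mathcal A_i$ has at most $S^2$ vertices, and that $\mathcal A_i$ uses at most $e^{S^2}$ sites. For fixed $K$, the choice $\lambda_i=2S$ gives
$$\mathbb P[\text{there are pairwise $S$-separated open }\Gamma_i\in\mathcal A_i]\le C(K)\prod_i\mathbb P[\mathcal A_i].\tag{1.8}$$
In all applications of (1.8), a member is a union of at most five connected sets of at most $2S$ vertices each. Each of these is placed, relative to a fixed site or to a vertex of an earlier one, in one of at most $S^{20}$ ways. Both size conditions then hold.

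We often sum (1.8) over a tree of pieces. A *diagram* prescribes a finite set $J\subset\mathbb Z^d$ and, for $i\le K$, integers $n_i,k_i$ and an event $E_i$. A *realization* consists of pairwise $S$-separated open sets $\Gamma_i$ as above, with the following structure.

- Each $\Gamma_i$ has a *base* $z_i$ and $k_i$ *ports*. These are vertices of the first layer, and each port is joined to $z_i$ inside $\Gamma_i$ by a path of size at most $n_i$.
- The openness of $\Gamma_i$ implies $E_i(z_i)$.
- We have $z_1=o$. For $i>1$, $z_i\in y+J$, where $y$ is a port of an earlier piece, whose index is specified by the diagram.

Fix the bases and ports, apply (1.8), and sum over their positions, starting from the last piece. This yields
$$\sum_{\text{bases, ports}}\mathbb P[\text{a realization exists}]\le C(K)\,|J|^{K-1}\prod_{i=1}^K\mathbb E\big[B_{n_i}^{k_i};E_i\big].\tag{1.9}$$

**Lemma 1.3.** *For each fixed integer $k\ge200$ and all $n$,*
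$$\|B_n\|_{3k}\le C(k)\,(d\vee\|B_n\|_k)^{40}.$$

*Proof.* Put $b=d\vee\|B_n\|_k$, let $s\ge b^2$ be an integer, and suppose that $B_n\ge s^{20}$. Let $T$ be a breadth-first spanning tree of $B(o,n)$, and let $\Gamma_1\ni o$ be a subtree with $s$ vertices.

Given $\Gamma_1,\dots,\Gamma_i$ with $i<k$, delete from $T$ the vertices that are $s$-related to their union. There are at most $s^{16}$ of these, so at most $2ds^{16}$ components remain. One of them has at least $s$ vertices. Let $\Gamma_{i+1}$ be a subtree of this component with $s$ vertices that contains its top vertex, which we take as base.

We obtain a realization of one of $C(k)$ diagrams, with $J=J_s$, $n_i=n$, $E_i=\{B_n\ge s\}$ and $\sum_ik_i=k-1$. Since $\mathbb E[B_n^j;B_n\ge s]\le b^ks^{j-k}$ for $j\le k$, (1.9) gives
$$\mathbb P[B_n\ge s^{20}]\le C(k)\big(s^{17}(b/s)^k\big)^k\le C(k)s^{-80k}.$$
Integrating this tail proves the lemma. ∎

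The last lemma of this section is where the symmetry of the lattice enters.

**Lemma 1.4.** *Let $f\ge0$ be a summable function on $\mathbb Z^d$ with $f(0)=0$, invariant under permutations and sign changes of the coordinates. Then*
$$\|f*f\|_2\le Cd^{-1/3}\|f\|_1\|f\|_2.$$

*Proof.* We have $\|f*f\|_2^2=\sum\prod_{i=1}^4f(x_i)$, the sum being over $x_1+\dots+x_4=0$. At the cost of a factor $4$, assume that $x_4$ has the smallest Euclidean norm. With $s=|x_1|^2+|x_2|^2+|x_3|^2>0$, this forces
$$\Big|\sum_{i<j\le3}x_i\cdot x_j\Big|\ge s/3.$$
Apply independent uniform symmetries to $x_1,x_2,x_3$. The three scalar products become orthogonal, with second moments $|x_i|^2|x_j|^2/d$. So the last inequality has probability at most $3/d$, and
$$\|f*f\|_2^2\le12d^{-1}\|f\|_\infty\|f\|_1^3.$$

Now normalize $\|f\|_1=1$. Let $f_1=f1\{f\le d^{1/3}\|f\|_2^2\}$, so that $\|f-f_1\|_1\le d^{-1/3}$. Then $\|f*f\|_2\le\|f_1*f_1\|_2+2d^{-1/3}\|f\|_2$. The previous bound, applied to $f_1$, completes the proof. ∎

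## 2 Loops and volume growth

Throughout this section we assume that
$$m(n)\le5n\qquad\text{and}\qquad\|B_n\|_{200}\le(2n)^{c_0},\qquad\text{for all }n\ge1.\tag{2.1}$$
The numerical constant $c_0$ is specified in the proof of Proposition 2.5, which shows that (2.1) improves itself. The main step is Proposition 2.3, on the rarity of long loops. By Lemma 1.3, (2.1) implies
$$\|B_n\|_k\le(dn)^C,\qquad\text{for }k\le10^5.\tag{2.2}$$

Set $M=20000$. Let $A$ be a large numerical constant, chosen after $c_0$. The constants $C$ that occur in exponents do not depend on $A$. Fix a power of two $\ell_0\ge100A$. A *scale* is a power of two $\ell\ge\ell_0$.

Consider the event that two disjoint open paths start from $u$ and $v$, have total size in $[\ell,2\ell)$, and end over sites that differ by $b$. Let $U(\ell)$ be the supremum of its probability over $u,v\in V$ and $b\in\mathbb Z^d$. We aim to prove that
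$$U(\ell)\le(d\ell)^{-A}.\tag{2.3}$$

Two vertices are *$\ell$-close* if $g(a,b)\ge(d\ell)^{-M}$. An *$\ell$-loop* is a pair of disjoint open paths of total size in $[\ell,2\ell)$, with $\ell$-close first vertices and $\ell$-close last vertices. It is *rooted* at either first vertex. If (2.3) holds at scale $\ell$, then (1.1), (1.3) and (2.2) give
$$\mathbb P[\text{an $\ell$-loop is rooted in }B(o,n)]\le(dn)^C(d\ell)^{-A/4}.\tag{2.4}$$

In an open tree, let $|a,b|$ be the size of the path from $a$ to $b$. The pair $(a,b)$ is a *chord of scale $\ell$* if $\ell\le|a,b|<2\ell$ and $a,b$ are $\ell$-close. Splitting $b$ off this path produces an $\ell$-loop rooted at $a$.

We first show how to cut a tree near one of its edges. Let $u,v\in V$ lie over $0$ and over a unit vector $e$. A *double tree* is a pair of disjoint finite open trees rooted at $u$ and $v$. We regard it as one tree by joining $u$ to $v$. A chord whose path crosses this edge gives a loop rooted at $u$. We use the following terms.

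- The *depth* $|a|$ is the size of the path to $a$ from the root of its own tree.
- The *rank* is the largest scale $\ell$ of a chord $(a,b)$ with $|a|,|b|\le4\ell$. It is $0$ if there is no such chord.
- A *leg* is a path that starts at a root and stays in the tree of that root.
- A *contact* is a pair $(a,b)\ne(u,v)$, one vertex from each tree, lying over equal or adjacent sites.

Our double trees come with $k\in\{2,3\}$ legs, which share no vertices other than roots. When $u,v$ lie in different layers, we only consider double trees that have a contact and exactly one leg at each root.

Let $\mathcal P$ be a set of paths, invariant under translations and under the exchange of layers. Let $F(x)$ be the probability that an open path in $\mathcal P$ leads from a neighbor of $o$ to $(x,1)$. If $\mathcal P$ contains the empty path, we add $1_{x=0}$ to $F(x)$.

**Lemma 2.1.** *Let $\ell=0$, or let $\ell$ be a scale satisfying (2.3). Consider double trees of rank $\ell$ whose legs belong to $\mathcal P$ after the deletion of any number $j\le8(\ell\vee\ell_0)$ of initial vertices. The probability that one exists, with legs ending over $x_1,\dots,x_k$, is at most*
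$$\sum_{z_1,\dots,z_k}Q_\ell(z_1,\dots,z_k)\prod_iF(x_i-z_i).\tag{2.5}$$
*Here $Q_\ell\ge0$, and its total mass is at most*

- *$(d\ell)^{-4}$, if $\ell>0$;*
- *$Cd^{-2}$, if $\ell=0$ and $u,v$ lie in the same layer;*
- *$d^{-2.2}$, if $\ell=0$ and $u,v$ lie in different layers.*

*Proof.* We choose a set of vertices, called the *core*, and a vertex $z_i$ on the $i$-th leg. The part of that leg after $z_i$ is its *tail*. We shall ensure that any $a,b$ in different pieces (core or tails) satisfy
$$g(a,b)\le d^{-1/2}n^{-4},\qquad\text{where }n=|a|\vee|b|.\tag{2.6}$$
The pieces will have boundedly many vertices at each depth. With $\lambda_i(x)=4\sqrt{(1+|x|_1)\log d}$, the sum in (1.4) is then at most $Cd^{-1/2}\log d\sum_nn^{-2}\le1$. Proposition 1.2 gives (2.5), with $Q_\ell(z)$ a constant times the probability that a core compatible with $z$ is open.

There are two sufficient conditions for (2.6). By (1.1), it holds if $n\le2\ell_0$ and $a,b$ lie over distinct sites. It also holds if
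$$|a,b|\ge\max(n/2,\,2\ell,\,\ell_0).\tag{2.7}$$
Indeed, the scale $\ell'$ with $\ell'\le|a,b|<2\ell'$ then exceeds both $\ell$ and $n/4$. By the definition of rank, $(a,b)$ is not a chord, so $g(a,b)<(dn/4)^{-M}$. Note also that $|a,b|\ge n$ whenever the path from $a$ to $b$ contains a root.

*The case $\ell>0$.* The core consists of the roots, the first $4\ell$ vertices of each leg, and the paths from the roots to the ends of a chord that realizes the rank. Among the first $8\ell$ vertices of leg $i$, let $z_i$ be the last one that is $\ell$-close to a vertex of the core.

By this choice, (2.6) holds between the core and tail vertices of depth at most $8\ell$. All other pairs satisfy (2.7). Let $B'=B(u,4\ell)\cup B(v,4\ell)$. An open core gives an $\ell$-loop rooted in $B'$, and makes each $z_i$ $\ell$-close to a vertex of $B'$. By (1.1), (2.2) and (2.4), the mass of $Q_\ell$ is at most
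$$C(d\ell)^{6M}\,\mathbb E\big[|B'|^3;\text{ an $\ell$-loop is rooted in }B'\big]\le(d\ell)^{C-A/8}\le(d\ell)^{-4}.$$

*The case $\ell=0$, one layer.* The core is $\{u,v\}$, and $z_i$ is the root of leg $i$. Vertices in different pieces lie over distinct sites and satisfy $|a,b|\ge n$. So (2.6) holds. By Lemma 1.1, the mass is at most $Cp^2\le Cd^{-2}$.

*The case $\ell=0$, two layers.* A contact $(a_0,b_0)$ has $|a_0,b_0|<\ell_0$, since otherwise the rank would be positive. The core consists of the paths from the roots to $a_0,b_0$ and the first $\ell_0$ vertices of each leg. Let $z_i$ be the last core vertex of leg $i$. Pairs in different layers satisfy (2.7). Pairs in the same layer lie over distinct sites, and satisfy (2.7) if $n>2\ell_0$. So (2.6) holds.

An open core implies the following event $D_0$: there are open paths from $u$ and $v$, of total size between $3$ and $\ell_0$, that end over equal or adjacent sites. Take such a pair of minimal total size.

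If the two paths share a site, minimality forces total size $3$, with all vertices over $\{0,e\}$. By Lemma 1.1, this has probability at most $Cd^{-9/4}$. Otherwise, they project to a cycle through the edge $\{0,e\}$, of some length $j\ge4$. There are at most $C(j)d^{j/2-1}$ such cycles, since each coordinate that is used is used at least twice. Their contribution is at most $C(\ell_0)d^{-3}$.

By Hölder's inequality, the mass of $Q_0$ is at most $C\|B_{\ell_0}\|_{200}^2\,\mathbb P[D_0]^{0.99}\le d^{-2.2}$. ∎

For a scale $r$, a path is *$r$-tame* if it has no chord of scale at least $r$. For real $n\ge2$, set
$$\tau_n(x)=2d\,\mathbb P[\text{an $r$-tame open path of size in $[n,2n]$ leads from $o$ to }(x,1)].$$
By (2.1), $\|\tau_n\|_1\le10n$.

**Lemma 2.2.** *Assume (2.3) for all scales below $r$. Let $n\ge100r$ and $f=\tau_{n/4}+\tau_{n/2}+\tau_{3n/4}$. Then*
$$\|\tau_n\|_1\le\frac Cn\|f\|_1^2,\qquad\|\tau_n\|_2\le d^{-1/4}\max_{j=1,2,3}\|\tau_{jn/4}\|_2.\tag{2.8}$$

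*Proof.* A path counted by $\tau_n$ has at least $n/5$ edges that split it into two parts of sizes in $[3n/8,9n/8]$. Each such edge turns the path into a double tree of rank less than $r$.

Apply Lemma 2.1 with $\mathcal P$ the set of $r$-tame paths of size in $[n/4,3n/2]$. Then $F\le D*f$, where $D$ is the uniform law on the unit vectors. The kernels $Q_\ell$ have total mass at most $Cd^{-2}$. Sum (2.5) over the rank and over the position and the $2d$ directions of the edge. With the factor $2d$ in the definition of $\tau_n$, we get
$$\tau_n\le\frac Cn\,q*f*f$$
for some $q\ge0$ with $\|q\|_1\le1$. The first bound follows. The second follows from Lemma 1.4, since $\|f\|_1\le15n$. ∎

**Proposition 2.3.** *The bound (2.3) holds for every scale $\ell$.*

*Proof.* Fix $u,v,b$ as in the definition of $U(\ell)$. Let $\gamma,\gamma'$ be the two paths, with $\gamma$ the longer one. By symmetry, and at the cost of a factor $2$, we may assume that $\gamma$ starts at $u=o$.

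*Small scales.* Suppose that $2\ell\le d^{1/8}$. We sum the bound of Lemma 1.1 over both paths. As $2dp\le5$, the sum over $\gamma'$ contributes at most $C^\ell$. Given $\gamma'$, the endpoint $x$ of $\gamma$ is fixed. A vertex of $\gamma$ has weight $d^{-1/4}$ if its site is used by $\gamma'$, and weight $p$ otherwise.

Call a step of $\gamma$ *fresh* if its coordinate has not been used before and vanishes in $x$. Such a coordinate must be used again, so at most half of the steps are fresh. The total weight of the choices for a fresh step is at most $2dp+2\ell d^{-1/4}\le6$. For any other step, it is at most $8\ell d^{-1/4}\le4d^{-1/8}$. Hence
$$U(\ell)\le C^\ell d^{-(\ell/2-1)/16}\le d^{-\ell/40}\le(d\ell)^{-A}.$$

*The induction step.* Let $2\ell>d^{1/8}$, and assume (2.3) at all smaller scales. Let $r$ be the largest power of two with $r^{60}\le\ell$, and set
$$R=r^3,\qquad L=d\ell,\qquad K=20000.$$
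Then $r\ge d^{1/500}$ and $L\le r^{600}$. We describe two unlikely structures, and then show that $\gamma,\gamma'$ must produce one of them.

Let $E$ be the event that a loop of some scale in $[r,\ell/2]$ is rooted in $B(o,R)$. By (2.4), $\mathbb P[E]\le L^Cr^{-A/4}$. A *$K$-fold loop* at $o$ is a realization of a diagram with $K$ pieces and
$$S\in\{R,L\},\qquad J=J_L,\qquad n_i=R,\qquad E_i=E,\qquad\textstyle\sum_ik_i=K-1.$$
By (1.9), (2.2) and the Cauchy–Schwarz inequality,
$$\mathbb P[\text{$K$-fold loop at }o]\le L^Cr^{-AK/8}\le L^{C-4A}.\tag{2.9}$$

Let $J'$ consist of $J_L$, of $\pm b$, and of plus or minus the difference of the sites of $u$ and $v$. A *bypass* at $z$ consists of an $r$-tame open path of size in $[2r^2,4r^2]$ from $z$ to some $y$, and of a *chain* from $z$ to $y$ that is $L$-separated from it. A chain is a sequence of at most five open paths of size at most $2\ell$. It is entered from $z$, traversed, and left towards $y$ by jumps whose displacements lie in $J'$.

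Iterating (2.8) $\lfloor\log_4(r/100)\rfloor$ times gives
$$\|\tau_{2r^2}\|_\infty\le r^{-c\log d}\le L^{-4A}.$$
To count chains, join $a,a'\in V$ if $a'\in B(a,2\ell)$ or if their sites differ by an element of $J'$. This defines a symmetric, invariant random graph. After biasing by $\deg(o)$, the degrees along its simple random walk form a stationary sequence. By Hölder's inequality, the mean number of $11$-step walks from $o$ is thus at most $\mathbb E[\deg(o)^{11}]\le L^C$. Applying (1.8) for each $y$ and summing, we get
$$\mathbb P[\text{bypass at }o]\le L^{C-4A}.\tag{2.10}$$

We claim that a $K$-fold loop or a bypass occurs at some vertex of $\gamma$. By (1.3), (2.9) and (2.10), this gives $U(\ell)\le L^{C-2A}\le L^{-A}$, as required.

Suppose first that no subpath of $\gamma$ of size $R$ is $r$-tame. Let $\Gamma_1$ be the first $R$ vertices of $\gamma$. Given $\Gamma_1,\dots,\Gamma_i$ with $i<K$, delete from $\gamma$ the vertices that are $R$-related to their union. There are at most $R^{16}$ of these, while $\gamma$ has size at least $R^{20}/2$. So some remaining stretch has size at least $R$. Let $\Gamma_{i+1}$ be its first $R$ vertices. Each piece has a chord of scale in $[r,R]$, and we obtain a $K$-fold loop at $o$.

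Suppose now that $\gamma$ has an $r$-tame subpath of size $R$. Inside it, choose consecutive blocks $I_1,\dots,I_N$ of $4r^2$ vertices each, with $N=40(K+7)$. Call their union $W$. From now on, "related" means $L$-related.

If a vertex is related to $a,a'\in W$, then $g(a,a')\ge\frac12L^{-14}\ge r^{-M}$ by (1.1). Tameness then gives $|a,a'|<r$. So a vertex is related to at most two blocks, and these are consecutive. Its *label* is the smallest index of a related block, if there is one.

Let $\rho$ be the following walk. It starts at the last vertex of $W$, runs to the end of $\gamma$, jumps to the end of $\gamma'$, runs back along $\gamma'$, jumps to $o$, and follows $\gamma$ to the first vertex of $W$. Its labels begin with $N$ and end with $1$.

We use the following observation twice. Suppose that two vertices, with labels at most $j-3$ and at least $j+2$, are joined by at most three subpaths of $\rho$ with jumps in $J'$, all separated from $I_j$. Then there is a bypass at a vertex of $I_j$. Indeed, jump from both vertices to $W$, follow $W$ towards $I_j$, and stop just before the first vertex related to $I_j$. On each side, one more jump in $J_L$ leads to a vertex among the first or last $r$ of $I_j$. The part of $I_j$ between these two vertices is the required tame path.

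If two consecutive labelled vertices of $\rho$ have labels that differ by at least $5$, the observation applies. So assume that labels change by at most $4$ at a time.

For $1\le k\le K+6$, let $\rho_k$ be the portion of $\rho$ that ends at the first vertex with label at most $40k+10$, and begins at the last earlier vertex with label at least $40k+20$. It is related only to blocks with index in $[40k+7,40k+24]$. Since their endpoints are labelled, these portions are disjoint. At most two of them contain a jump, and at most four have more than $\ell/2$ vertices. Keep $K$ of the others, with indices $k(1)<\dots<k(K)$.

If two retained portions $\rho_k,\rho_{k'}$ with $k<k'$ are not separated, the observation applies with $j=40k+30$. So assume that they are pairwise separated. Each $\rho_k$ is disjoint from $W$, and its two ends are related to vertices of $W$. With the part of $W$ between these vertices, it forms a loop of some scale in $[r,\ell/2]$.

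Define subpaths $W_1,\dots,W_K$ of $W$ as follows. The path $W_i$ ends with the block $I_{40k(i)+30}$. The path $W_1$ starts where $W$ starts, and $W_{i+1}$ starts just after the last vertex of $W$ related to $W_i$. This starting point lies in $I_{40k(i)+31}$. The sets $W_i\cup\rho_{k(i)}$ are then pairwise separated, and they form a $K$-fold loop at the first vertex of $W$. This proves the claim. ∎

Lemma 2.1 is now available at all ranks. Take for $\mathcal P$ the set of all paths of size at most $n$, including the empty one, so that $\|F\|_1\le1+m(n)$. Summing (2.5) gives
$$\sum_{x,y}\mathbb P[\text{an open path of size at most $n$ from $x$ to $y$ visits }o]\le C(1+m(n))^2,\tag{2.11}$$
$$\mathbb E[B_n^2]\le C(1+m(n))^3.\tag{2.12}$$
For (2.12), we use the subtree of a breadth-first tree spanned by $o$ and two vertices of $B(o,n)$. Translating its center to $o$ gives a double tree with three legs, unless it is a single vertex.

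We also need a lower bound. In one layer, suppose that $0$ and $e$ are open and that removing the edge $\{0,e\}$ disconnects their cluster. Let $N_n$ count the pairs $(x,y)$ that are reached from $0$ and $e$, respectively, by open paths of size at most $n$ avoiding this edge. In all other cases, set $N_n=0$.

**Lemma 2.4.** *With $\varepsilon_n=d^{-2.1}(1+m(n))^2$, we have*
$$\mathbb E[N_n]\ge\mathbb E[B_n]^2-\varepsilon_n.$$
*If $\beta=1$, then also $\mathbb E[N_n;\xi_0\le h]\ge\mathbb E[B_n]^2-3\varepsilon_n$.*

*Proof.* Let $u=o$, $v=(e,2)$ and $X=|B(u,n)|\,|B(v,n)|$. By positive association, $\mathbb E[X]\ge\mathbb E[B_n]^2$.

Let $\mathcal D$ be the event that the clusters of $u$ and $v$ contain a pair $(a,b)\ne(u,v)$ over equal or adjacent sites. On $\mathcal D$, any two open paths from $u$ and $v$ extend to a double tree with a contact. By Lemma 2.1, $\mathbb E[X;\mathcal D]\le\varepsilon_n$.

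Explore the cluster of $u$ in the first layer, never examining the site $e$. Form a configuration on $\mathbb Z^d$ by using the first layer at the examined sites and the second layer elsewhere. Given $\xi$, it has the law of a single layer. Outside $\mathcal D$, it satisfies $N_n\ge X$. Indeed, when $X>0$, the cluster of $v$ avoids the examined sites, and $\{0,e\}$ is the only edge with two open ends that leaves the explored cluster. This proves the first bound.

If $\beta=1$ and $\xi_0>h$, the vertex $(0,2)$ is open with conditional probability at least $\frac12$. By Harris' inequality given $\xi$,
$$\mathbb E[X;\xi_0>h]\le2\,\mathbb E[X;(0,2)\text{ is open}]\le2\,\mathbb E[X;\mathcal D].$$
The second bound follows. ∎

**Proposition 2.5.** *Under (2.1), both bounds in (2.1) hold with an extra factor $0.9$ on the right.*

*Proof.* An edge that separates two vertices lies on every open path between them. Translation invariance therefore gives $2d\,\mathbb E[N_n]\le2n\,\mathbb E[B_{2n}]$. By Lemma 2.4,
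$$m(n)^2\le2n\,m(2n)+4d^{-0.1}(1+m(n))^2\le(20+144d^{-0.1})n^2.$$
Hence $m(n)\le4.5n$.

For the second bound, put $k=200$. The variable $B_n^k$ counts $k$-tuples of vertices of $B(o,n)$. Given a tuple, let $T$ be the subtree of a breadth-first tree spanned by it and $o$. Call $o$, the vertices of the tuple and the branch points of $T$ *special*.

Suppose that $n\le d^{1/8}$. Split $T$ into at most $2k$ disjoint paths, each ending at a special vertex, and each but the first starting next to the end of an earlier one. By (1.1), they are $d^{1/8}$-separated. Apply (1.9), with one port per piece and $J$ the set of unit vectors. This gives $\mathbb E[B_n^k]\le C(5n)^{2k}$, so that
$$\|B_n\|_k\le c_1n^2,$$
with $c_1$ independent of $c_0$. We fix $c_0\ge4000$ such that $0.9\cdot2^{c_0}\ge c_1$, which settles this case.

Suppose that $n>d^{1/8}$. Put $L=dn\le n^9$, and let $r$ be the largest power of two with $r^{240}\le n$. Let $E$ be the event that a loop of scale at least $r$ is rooted in $B(o,n)$. By (2.2) and (2.4), for $A$ large,
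$$\|B_n1_E\|_k\le\|B_n\|_{2k}\,\mathbb P[E]^{1/(2k)}\le1.$$

Outside $E$, vertices of $T$ with $|a,b|\ge r$ are not $L$-related, because $r^M\ge L^7$. The special vertices divide $T$ into at most $2k$ segments. From each segment of size greater than $10r$, remove the middle part, keeping $r$ vertices at each end. What remains of $T$ is a union of components with at most $20kr$ vertices each, which we call *hubs*.

Trim each middle part so that it starts just after its last vertex related to the hub above it, and ends just before its first vertex related to the hub below it. This removes at most $r$ vertices at each end. The hubs and the trimmed paths are pairwise $L$-separated. They realize a diagram with $J=J_L$ and at most $4k+1$ pieces. Each path has one port. The hubs have at most $3k$ ports in total, including the vertices of the tuple. By (1.9), Lemma 1.3 and (2.1),
$$\|B_n1_{E^c}\|_k\le CL^{64}n^2\big(1\vee\|B_{20kr}\|_{3k}\big)^3\le C(c_0)\,n^{578}d^{120}r^{120c_0}\le C(c_0)\,n^{1538+c_0/2}.$$
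As $c_0\ge4000$ and $n$ is large, we conclude that $\|B_n\|_k\le0.9(2n)^{c_0}$. ∎

## 3 Critical behavior in high dimension

We now remove the assumption (2.1), show that critical balls grow linearly, and deduce the main theorem.

**Proposition 3.1.** *Let $\beta=1$. Then (2.1) holds for all $h\in[h_*,h_*+1]$. Moreover, at $h=h_*$,*
$$m(n)\ge cn,\qquad\text{for all }n\ge C.\tag{3.1}$$

*Proof.* Fix $h\in(h_*,h_*+1]$, let $\beta$ vary, and set
$$\Psi(\beta)=\sup_{n\in\{1,2,\dots\}}\max\Big\{\frac{m(n)}{5n},\ \frac{\|B_n\|_{200}}{(2n)^{c_0}}\Big\}.$$
Each term is continuous in $\beta$. By (1.2), the terms tend to $0$ as $n\to\infty$, uniformly in $\beta$. So $\Psi$ is continuous. We have $\Psi(0)=0$, and Proposition 2.5 excludes values in $(0.9,1]$. Hence $\Psi(1)\le0.9$. Since $B_n$ depends on finitely many sites, (2.1) extends to $h=h_*$ by continuity.

From now on, $\beta=1$. We next show that
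$$\mathbb E\big[|\mathcal C^{h_*}|^{200}\big]=\infty.\tag{3.2}$$
Suppose instead that $\||\mathcal C^{h_*}|\|_{200}\le b$ for some $b\ge d$. At any level near $h_*$ where $\|B_n\|_{200}\le3b$, Lemma 1.3 gives $\|B_n\|_{600}\le b'$, with $b'=C(3b)^{40}$. For integers $t\ge1$, it follows that
$$\|B_n\|_{200}\le\big\||\mathcal C^h|\wedge t\big\|_{200}+(b')^3t^{-2}.$$
Choose $t$ so that the last term is at most $b/2$. Then choose $\varepsilon>0$ so that the first term on the right is at most $2b$ for $h\in[h_*-\varepsilon,h_*]$. On this interval, the continuous function $h\mapsto\|B_n\|_{200}$ avoids $(2.5b,3b]$, so it stays below $3b$ for every $n$. Thus $\eta(h_*-\varepsilon)=0$, which contradicts the definition of $h_*$. This proves (3.2).

Now take $h=h_*$. Define $\sigma_n$ like $\tau_n$, but without the tameness condition, and put $a(n)=\|\sigma_n\|_1/n$. For $n\ge200\ell_0$, apply Lemma 2.2 with the scale $r\in(n/200,n/100]$. By (2.2) and (2.4), paths that are not $r$-tame contribute at most $(dn)^C(dr)^{-A/8}\le n^{-A/10}$ to $\|\sigma_n\|_1$. Therefore
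$$a(n)\le c_2\max_{j=1,2,3}a(jn/4)^2+n^{-A/10}.\tag{3.3}$$

Let $n_0$ exceed a large numerical constant, and suppose that $a\le1/(4c_2)$ on $[n_0/4,n_0]$. By (3.3), this bound persists for all larger $n$. Using (3.3) again, we get first $a(n)\to0$ and then $a(n)=O(n^{-A/10})$.

The cluster of $o$ differs from $B(o,n)$ with probability at most $na(n)$. Summing over powers of two and using (2.2), we obtain, for $A$ large,
$$\mathbb E\big[|\mathcal C^{h_*}|^{200}\big]\le C(d)+\sum_{n=2,4,8,\dots}\|B_{2n}\|_{400}^{200}\,(na(n))^{1/2}<\infty.$$
This contradicts (3.2). So $a(n)>1/(4c_2)$ for some $n\in[n_0/4,n_0]$. Hence $m(2n_0)\ge n_0/(16c_2)$, which proves (3.1). ∎

We come to the main result.

**Theorem 3.2.** *There exists $d_0$ such that, for all $d\ge d_0$,*
$$\frac{c(d)}{h-h_*}\le\chi(h)\le\frac2{h-h_*},\qquad\text{for }h_*<h\le h_*+1,\tag{3.4}$$
$$c(d)\,n^{-1/2}\le\mathbb P[|\mathcal C^{h_*}|\ge n]\le C(d)\,n^{-1/2},\qquad\text{for }n\ge1,\tag{3.5}$$
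$$\eta(h)\le C(d)(h_*-h),\qquad\text{for }h\le h_*.\tag{3.6}$$
*In particular, $\{\varphi\ge h_*\}$ almost surely has no infinite cluster. Moreover,*
$$\lim_{d\to\infty}2d\,\mathbb P[\varphi_0\ge h_*]=1.\tag{3.7}$$

*Proof.* We begin with (3.4). Let $\chi_n(h)=\mathbb E[B_n]$, which increases to $\chi(h)$. Russo's formula, applied conditionally on $\xi$, and translation invariance give
$$-\chi_n'(h)=\sum_{x,y}\mathbb E\big[\mathsf p'(\xi_0);\ o\text{ is pivotal for }y\in B(x,n)\big].\tag{3.8}$$

If $o$ is pivotal, some path of size at most $n$ from $x$ to $y$ through $o$ is open except possibly at $o$. By positive association, requiring $o$ to be open as well costs at most a factor $p$. Since $\mathsf p'\le1$, (2.11) yields
$$-\chi_n'\le C(d)(1+\chi_n)^2\qquad\text{on }[h_*,h_*+1].$$
We integrate, and use that $\chi_n(h_*)\to\infty$ by (3.1). This gives $1+\chi(h)\ge c(d)/(h-h_*)$. As $\chi(h)\ge\mathbb P[\varphi_0\ge h_*+1]$, the lower bound in (3.4) follows.

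For the upper bound, note that $\mathsf p'(s)\ge\mathsf p(s)$ when $s\le h$. For each pair counted by $N_n$, the origin is open and pivotal for $y\in B(x,2n)$. By (3.8) and Lemma 2.4,
$$-\chi_{2n}'\ge\mathbb E[N_n;\xi_0\le h]\ge\chi_n^2-3d^{-2.1}(1+2d\chi_n)^2.$$
Fix $h'\in(h_*,h_*+1]$. We may assume that $2d\chi(h')\ge1$, since the bound is trivial otherwise. Integrating and letting $n\to\infty$, we get
$$\chi(h)\ge Y(h):=\chi(h')+\frac12\int_h^{h'}\chi(s)^2\,ds,\qquad\text{for }h_*<h<h'.$$
The function $Y$ is finite by (1.2), and $(1/Y)'\ge\frac12$ almost everywhere. Hence $1/\chi(h')\ge(h'-h_*)/2$, which completes the proof of (3.4).

We turn to the upper bounds in (3.5) and (3.6), following [H]. Write $\pi_h(n)=\mathbb P[|\mathcal C^h|\ge n]$ and $\pi=\pi_{h_*}$. Reveal $\xi$, and then explore the cluster of $o$ by revealing the values $\xi_v+Z_v-h$ one at a time. Stop when the cluster is exhausted or $n$ of its vertices are found. At most $1+2d(|\mathcal C^h|\wedge n)$ values are revealed.

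Each revealed value contributes $\varepsilon^2$ to the relative entropy of the exploration at level $h_*$ with respect to the one at level $h_*\pm\varepsilon$. By the chain rule, this entropy is at most
$$\mathcal H=\varepsilon^2\Big(1+2d\sum_{j\le n}\pi(j)\Big).$$
The relative entropy between Bernoulli laws with parameters $s,t$ is at least $(s-t)^2/(2(s\vee t))$. Consequently,
$$\pi(n)\le2\pi_{h_*+\varepsilon}(n)+2\mathcal H,\qquad\pi_{h_*-\varepsilon}(n)\le2\pi(n)+2\mathcal H.\tag{3.9}$$

Take $\varepsilon=\delta n^{-1/2}$ with $\delta\le1$, and let $b_n=\max_{j\le n}\sqrt j\,\pi(j)$. By Markov's inequality and (3.4), $\pi_{h_*+\varepsilon}(n)\le2/(\varepsilon n)$. The first inequality in (3.9) then gives
$$b_n\le4/\delta+C(d)\delta^2(1+b_n).$$
Choosing $\delta$ small shows that $b_n\le C(d)$. This is the upper bound in (3.5), and it implies $\eta(h_*)=0$. The second inequality in (3.9), with $\varepsilon\le1$ and $n=\lceil\varepsilon^{-2}\rceil$, gives $\eta(h_*-\varepsilon)\le C(d)\varepsilon$. This proves (3.6).

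For the lower bound in (3.5), take $h=h_*$ and an integer $t\ge1$. We have
$$\mathbb E[B_n;|\mathcal C^{h_*}|<t]\le\sum_{j\le t}\pi(j)\le C(d)\sqrt t.$$
By (3.1), there is $n\le C'(d)\sqrt t$ for which $\mathbb E[B_n]$ exceeds the right side by at least $\sqrt t$. The Cauchy–Schwarz inequality and (2.12) give
$$t\le\mathbb E[B_n^2]\,\pi(t)\le C(d)\,t^{3/2}\pi(t),$$
as required.

It remains to prove (3.7). Let $p=\mathbb P[\varphi_0\ge h_*]$, fix a large $n$, and let $d\to\infty$. By (3.1) and Lemma 1.1,
$$cn\le m(n)\le2\sum_{j=1}^n(2dp)^j.$$
As $n$ is arbitrary, $\liminf2dp\ge1$.

Conversely, there are $(1-o(1))(2d)^{n-1}$ paths of size $n$ from $o$ whose steps use distinct coordinates. Each is open with probability at least $p^n$, by positive association. Each shares its endpoint with fewer than $n!$ others. By Lemma 1.1, two distinct such paths are both open with probability at most $2p^{n+1}$. Since $2dp\le5$, inclusion–exclusion gives
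$$5n\ge m(n)\ge(1-o(1))(2dp)^n.$$
Thus $\limsup2dp\le(5n)^{1/n}$ for every $n$, and (3.7) follows. The expansion of $h_*^2$ in (0.5) follows from the Gaussian tail asymptotics and $g(0)=1+O(1/d)$. ∎

**Remark 3.3.**

1) An open path from $o$ to $(x,1)$ becomes a pair of paths when its last vertex is split off. So Proposition 2.3 also bounds the critical two-point function. For every $A>0$ and all $d\ge d_0(A)$,
$$\mathbb P[x\in\mathcal C^{h_*}]\le C(d)\,|x|^{-A},\qquad\text{for }x\ne0.$$
The expected order is $|x|^{2-d}$. We do not obtain it, nor a lower bound matching (3.6).

2) Whether $\eta(h_*)=0$ for $3\le d<d_0$ is left open. The proofs for Bernoulli percolation in [Le], [O], [WY] use both independence and translation invariance. Conditioning on $\xi$ provides the first and destroys the second, and we have not been able to overcome this.
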